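# Simple holonomic modules of double affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Deligne–Langlands classification for double affine Hecke algebras from integrable modules to holonomic modules. We also prove that an arbitrary simple module is determined by its Langlands parameter, and that non-holonomic parameters need not occur.

## Contents

1. Introduction
2. Reminder on double affine Hecke algebras
3. The generic fibre
4. Minimal extensions
5. Holonomic modules
6. Induced modules
7. Tempered modules and the classification
8. The non-holonomic case

## 1. Introduction

**1.0.** Let $H=H_{\tau,\zeta}$ be the double affine Hecke algebra of a simply connected simple group of rank $n$, and let $R=\mathbb C[T]$ be its subalgebra of Laurent polynomials. Suppose that $\tau,\zeta$ are not roots of unity. Vasserot [V, Theorem 7.6] classified, by triples $(s,e,\chi)$, the simple modules which are *integrable*, i.e. locally finite over $R$. A second proof is given in [VV2]. See [BEG] for $\zeta=1$, [Su] for type $A$, and [Li] for degenerate algebras with the unequal parameters coming from cuspidal local systems. All these classifications assume local finiteness. This excludes the polynomial representation and the modules defined by rational difference equations.

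Here we drop this assumption. To every simple $H$-module we attach a conjugacy class of quadruples $(U,e,\chi,E)$. The semisimple element is replaced by a translate $U$ of a subtorus of $T$. The pair $(e,\chi)$ is a Springer pair for the group whose roots are trivial on $U$. The last term $E$ is an irreducible difference module over the field $\mathbb C(U)$, equivariant under the symmetries of $(U,e,\chi)$.

Our main result, Theorem 7.6, says that *a simple module is determined by its parameter, and the simple holonomic modules correspond bijectively to the parameters with $\dim E<\infty$*. Integrable modules are the case $\dim U=0$. In rank one every simple module is holonomic, so all simple modules are classified.

The holonomic parameters are the same as for $H_{\tau,1}$, the crossed product of a quantum torus by the Weyl group. One may ask whether this remains true for all simple modules. Proposition 8.2 shows that it does not, as soon as $n\geq2$ and $\zeta\notin\tau^{\mathbb Z}$.

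**1.1.** The argument is algebraic. It has three steps.

*Step 1.* We localize a simple module at its associated primes in $R$. They form a single orbit of translates of subtori. The result is a simple module over an algebra $\mathbf A$, from which the original module can be recovered.

*Step 2.* We prove that a simple $\mathbf A$-module of finite rank contains a simple $H$-module. The intertwiners generate an algebra which is smaller than a quantum torus, but which is covered by finitely many quantum tori, and this gives the required chain condition. We then prove that finite rank is equivalent to holonomicity.

*Step 3.* We classify the simple $\mathbf A$-modules. Each associated prime defines an affine subspace of the real apartment. Minimizing its distance to the fundamental alcove produces a tempered module of a parahoric subalgebra, to which the theorem of Kazhdan and Lusztig applies.

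**1.2.** Section 2 fixes the notation. Step 1 is carried out in Section 3, Step 2 in Sections 4 and 5, and Step 3 in Sections 6 and 7. The counterexample occupies Section 8.

**1.3.** Several ideas come from earlier work.

First, classifying simple modules through a localization is Block's method [B]. Intertwiners are due to Cherednik [C], clans appear in [VV1], and the conditions on poles and zeros used in 5.2 and 8.2 are those of [GKV].

Second, Lemmas 4.1 and 4.2 are variants of results of Sabbah [Sa]. We prove them by Joseph's argument for the Bernstein inequality and by an argument of Ore–Sato type. For rational Cherednik algebras, holonomic modules and their minimal extensions are studied in [Lo], [T], [BET]. Non-holonomic simple modules go back to [St], and to [MP] for multiparameter quantum tori.

Third, Section 6 is modelled on the Langlands classification for affine and graded Hecke algebras [E], [So]. The use of a homomorphism $\mathbb C^\times\to\mathbb Q$ to select a parahoric subgroup is already in [V, 6.3]. Lemma 7.2 adapts Lusztig's first reduction theorem [Lu].

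Finally, some questions are not settled here. We do not treat the case where $\tau$ is a root of unity. We do not decide exactly which parameters with $\dim E=\infty$ occur. For integrable modules we do not compare our labelling with the geometric one of [V].

**1.4. General conventions.** The number $\tau\in\mathbb C^\times$ is never a root of unity. The number $\zeta\in\mathbb C^\times$ is arbitrary in Sections 2 to 6. A simple $H$-module $L$ is *holonomic* if
$$2\operatorname{GKdim}L=\operatorname{GKdim}(H/\operatorname{Ann}L).$$
For rational Cherednik algebras this is equivalent to Losev's definition, see [T]. A *coset* is a translate of a subtorus. Constants implied by $O(\cdot)$ are independent of $k$.

## 2. Reminder on double affine Hecke algebras

**2.1.** Let $\Phi_0$ be a reduced irreducible root system of rank $n$, with Weyl group $W_0$, weight lattice $X$ and coroot lattice $Y$. Let $\Phi=\Phi_0+\mathbb Z\delta$ be the set of real affine roots, $\Phi^+$ the positive ones, and $a_i$, $i\in I$, the simple ones. For $a=\alpha+j\delta$ put $\bar a=\alpha$ and $a^\vee=\alpha^\vee$. Let $W=W_0\ltimes Y$ be the affine Weyl group, and write $\bar w\in W_0$ for the linear part of $w$.

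Give $\mathfrak a=Y\otimes\mathbb R$ a rational $W_0$-invariant scalar product. Roots are affine functions on $\mathfrak a$, with $\delta=1$, and $Y$ acts by translations. Let $C$ be the open fundamental alcove. For $J\subsetneq I$ we have the finite root system $\Phi_J$, its Weyl group $W_J$, and the set $W^J=\{w\,;\,wa_j>0,\ \forall j\in J\}$.

The group $W$ acts on $T=Y\otimes\mathbb C^\times$, the element $\lambda\in Y$ acting as multiplication by $\tau^\lambda=\lambda\otimes\tau$. Put $R=\mathbb C[T]$, $K=\mathbb C(T)$ and $x^{\mu+j\delta}=\tau^jx^\mu$ for $\mu\in X$. Then $w(x^a)=x^{wa}$, and $s_a$ fixes every point where $x^a=1$. For a subgroup $\Lambda\subset Y$, the Zariski closure of $\tau^\Lambda$ has dimension $\operatorname{rank}\Lambda$.

**2.2.** Put $\partial_af=(f-s_af)/(1-x^{-a})$. The algebra $H$ is generated by $R$ and elements $t_i$, $i\in I$, subject to the braid relations, to $(t_i-\zeta)(t_i+1)=0$, and to
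$$t_if-s_i(f)t_i=(\zeta-1)\partial_{a_i}f.\tag{2.2.1}$$
The algebra of [V] has one more generator, see Remark 7.6.(ii). We have $H=\bigoplus_wt_wR$, and $H$ embeds in $K\rtimes W$ by $t_i\mapsto t_{a_i}$, where
$$t_a=c_as_a+\frac{\zeta-1}{1-x^{-a}},\qquad c_a=\frac{1-\zeta x^{-a}}{1-x^{-a}}.\tag{2.2.2}$$
See [C], [GKV]. Equivalently, $t_a=\zeta-(1-\zeta x^{-a})\partial_a$. The intertwiners
$$\varphi_w=\prod_{a\in\Phi^+\setminus w\Phi^+}(1-\zeta x^{-a})\cdot w$$
belong to $H$. Indeed $\varphi_w$ is a product of $\ell(w)$ elements $\varphi_{s_i}=(1-x^{-a_i})t_i-\zeta+1$.

## 3. The generic fibre

The algebra $\mathbf A$ is introduced in 3.1–3.3. It is related to simple $H$-modules in 3.4–3.5.

**3.1.** Let $V\subset T$ be an irreducible closed subvariety, with local ring $(O_V,\mathfrak m_V)$ and function field $\mathbb C(V)$. Let $\Gamma_V\subset W$ be its stabilizer, and put $\Lambda_V=\Gamma_V\cap Y$. If $V$ is a coset of a subtorus $S$, then $\Lambda_V$ is the cocharacter lattice of $S$.

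Put $\Phi_V=\{a\in\Phi\,;\,x^a|_V=1\}$. Its reflection group $W_V$ fixes $V$ pointwise, hence it is finite.

A root $a$ is *$V$-singular* if $x^a$ is constant on $V$ with value $1$, $\zeta$ or $\zeta^{-1}$. There are finitely many such roots. The components of the complement of their hyperplanes in $\mathfrak a$ are the *$V$-clans*. If $x^a$ is constant on $V$ then $\bar a$ vanishes on $\Lambda_V$. So the clans are stable under $\Lambda_V\otimes\mathbb R$, and $\Lambda_V$ commutes with $W_V$.

**3.2.** Fix a $W$-orbit $\mathbf o$ of such subvarieties. Put
$$\mathbf S=\bigoplus_{V\in\mathbf o}O_V1_V\ \subset\ \Big(\bigoplus_{V\in\mathbf o}K1_V\Big)\rtimes W.$$
The operator $\partial_{a_i}$ preserves $\mathbf S$. Indeed, if $a_i\notin\Phi_V$ then $1-x^{-a_i}$ is a unit in $O_V$ and $O_{s_iV}$. If $a_i\in\Phi_V$ then every element of $O_V$ has an $s_i$-invariant denominator. Relation (2.2.1) holds for $f\in\mathbf S$. Hence
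$$\mathbf A=H\mathbf S=\mathbf SH=\bigoplus_wt_w\mathbf S$$
is an algebra, possibly without unit.

By an *$\mathbf A$-module* we always mean a module $M=\bigoplus_VM_V$, with $M_V=1_VM$, such that each element of $M_V$ is killed by a power of $\mathfrak m_V$. The same convention applies to the subalgebras of $\mathbf A$ used below. We call $V$ a *weight* of $M$ if $M_V\neq0$.

An $\mathbf A$-module is the same as an $\mathbf S$-module of this kind with operators $t_i$ satisfying the braid relations, the quadratic relations, and (2.2.1) for $f\in\mathbf S$. In particular it is an $H$-module.

**3.3.** Put $D(y,V)=\{\theta\in K\rtimes W_V\,;\,y\theta1_V\in\mathbf A\}$.

**Lemma.** *(i) If $C$ and $w^{-1}C$ lie in the same $V$-clan, then $w1_V$ and $w^{-1}1_{wV}$ belong to $\mathbf A$, and $w1_V\in t_wO_V^\times1_V+\sum_{y<w}t_yO_V1_V$.*

*(ii) We have $\mathbf A1_V=\bigoplus_{y\in W/W_V}yD(y,V)1_V$. The elements of $D(y,V)$ preserve $O_V\subset K$, and $D(y,V)$ is a finitely generated right $O_V$-module.*

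*(iii) The module $z^{-1}D(y,zV)z$ depends only on the $V$-clans containing $z^{-1}C$ and $(yz)^{-1}C$.*

*Proof.* If $a_i$ is not $V$-singular then $c_{a_i}$ and $1-x^{-a_i}$ are units in $O_V$ and $O_{s_iV}$. By (2.2.2) this gives (i) for $w=s_i$. The general case follows by induction along a reduced word.

The algebra $\mathbf A$ is generated by $\mathbf S$, the elements $t_i1_V$ with $a_i\in\Phi_V$, and the elements $c_{a_i}s_i1_V$ with $a_i\notin\Phi_V$. Each of them lies in one of the spaces $y(K\rtimes W_V)1_V$, and so do their products. This gives the decomposition in (ii). The generators preserve $\mathbf S$. So $D(y,V)$ embeds in the algebra of $O_V^{W_V}$-linear endomorphisms of $O_V$, which is a Noetherian module.

By (i), if $z^{-1}C$ and $z'^{-1}C$ lie in the same $V$-clan then $z'z^{-1}1_{zV}$ and its inverse lie in $\mathbf A$. Multiplying by such elements on both sides gives (iii). ∎

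**3.4. Proposition.** *A simple $H$-module $L$ embeds in a simple $\mathbf A$-module $\tilde L$. The orbit $\mathbf o$ and the isomorphism class of $\tilde L$ are unique. A simple $\mathbf A$-module has at most one simple $H$-submodule.*

*Proof.* Let $M'$ be an $H$-submodule of an $\mathbf A$-module $M$ with $\mathbf SM'=M$. Then
$$\text{for each }u\in M_V\text{ there is }f\in R\setminus\mathfrak m_V\text{ with }fu\in M'.\tag{3.4.1}$$
Indeed $u=f_1^{-1}1_Vl$ with $l\in M'$, and some $f_2\notin\mathfrak m_V$ kills the other components of $l$. If $M$ is simple this applies to every $M'\neq0$, because $\mathbf SM'$ is $\mathbf A$-stable. So any two nonzero $H$-submodules meet, which proves the last assertion.

Let $\mathbf o$ be the orbit of an associated prime of the $R$-module $L$. Since $R^{s_i}$ commutes with $t_i$, the elements killed by a product of primes in $\mathbf o$ form an $H$-submodule. It is equal to $L$. Put $\tilde L=\bigoplus_{V\in\mathbf o}O_V\otimes_RL$.

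For $J\subsetneq I$, the partial sum over an orbit $W_JV$ is the localization of $L$ at the prime $\mathfrak m_V\cap R^{W_J}$ of $R^{W_J}$. So the $t_i$ act on $\tilde L$ and satisfy the relations of $H$. Let us check (2.2.1) for $f\in\mathbf S$. On $\tilde L_V$ with $s_iV=V$ it follows from $R^{s_i}$-linearity. If $s_iV\neq V$, it amounts to the semilinearity of $\varphi_{s_i}:\tilde L_V\to\tilde L_{s_iV}$, which follows from the case $f\in R$.

Thus $\tilde L$ is an $\mathbf A$-module. The map $L\to\tilde L$ is nonzero, hence injective, and $\mathbf SL=\tilde L$. By (3.4.1) a nonzero $\mathbf A$-submodule meets $L$. So $\tilde L$ is simple. If $L$ embeds in another simple module $M$, then the associated primes of $L$ are weights of $M$, and the natural map $\tilde L\to M$ is an isomorphism. ∎

**3.5. Lemma.** *The weights of $\tilde L$ are cosets.*

*Proof.* Suppose that $V\in\mathbf o$ is not a coset. Then some character $x^\mu$ is trivial on the stabilizer of $V$ in $T$ and is not constant on $V$. It is fixed by $\Lambda_V$, which has finite index in $\Gamma_V$. So it is integral over $R^{\Gamma_V}$, and some $f\in R^{\Gamma_V}$ is not constant on $V$.

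Let $z$ act on $\tilde L_{wV}$ by $w(f)$. This is an $H$-endomorphism of $\tilde L$, so it preserves the socle $L$. Since $H$ has countable dimension, $z$ acts on $L$ by a scalar $c$. But $f-c\in O_V^\times$, so $z-c$ is invertible. This is a contradiction. ∎

**3.6.** By Lemma 3.3.(i) the group $\Lambda_V$ acts semilinearly on $M_V$. We say that $M$ has *finite rank* if each $M_V$ has finite length over $O_V$.

**Lemma.** *Let $M$ be a simple $\mathbf A$-module.*

*(i) There is an integer $N_0$ with $\mathfrak m_V^{N_0}M_V=0$ for all $V$.*

*(ii) If some $M_V$ contains a nonzero $\Lambda_V$-stable $O_V$-submodule $E$ of finite length, then $M$ has finite rank.*

*Proof.* The $W_V$-invariant elements of $\mathfrak m_V$ generate an ideal containing $\mathfrak m_V^{N_0}$, with $N_0$ independent of $V\in\mathbf o$. By Lemma 3.3.(ii), the vectors killed by these ideals form a nonzero submodule. This proves (i).

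In (ii) we have $M=\mathbf AE$. The set $\{y\,;\,yV=V'\}$ is finite modulo $\Lambda_V$. So $M_{V'}$ is a finite sum of spaces $yD(y,V)E$, and each has finite length by Lemma 3.3.(ii). ∎

## 4. Minimal extensions

Subsections 4.1–4.2 concern quantum tori. They are applied to intertwiners in 4.3 and to $H$ in 4.4.

**4.1.** Let $V$ be a coset of dimension $d$. Put $\Lambda=\Lambda_V$ and $\mathbf Q=\mathbb C[V]\rtimes\Lambda$. Choose coordinates $z_1,\dots,z_d$ on $V$ and a basis $\lambda_1,\dots,\lambda_d$ of $\Lambda$ with $\lambda_iz_j=\tau^{\delta_{ij}}z_j\lambda_i$. Let $\mathbf Q_k$ be the span of the monomials with all exponents in $[-k,k]$.

**Lemma.** *If $\dim\mathbf Q_ku=O(k^d)$ then the module $\mathbf Qu$ has finite length. This holds over any extension field of $\mathbb C$.*

*Proof.* Let $u'\neq0$ be a vector in any $\mathbf Q$-module, and suppose that $h\in\mathbf Q_k$ kills $\mathbf Q_ku'$. Then $ghg^{-1}u'=0$ for all monomials $g\in\mathbf Q_k$. By Vandermonde, each term of $h$ kills $u'$. Hence $h=0$.

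So $\mathbf Q_k$ embeds in $\operatorname{Hom}(\mathbf Q_ku',\mathbf Q_{2k}u')$, and $\dim\mathbf Q_{2k}u'\geq(2k+1)^d$. A chain of length $r$ in $\mathbf Qu$ therefore gives $r(2k+1)^d\leq\dim\mathbf Q_{2k+k_0}u$ for some $k_0$ and all $k$. This bounds $r$. ∎

**4.2.** Call a cocycle $g:\Lambda\to\mathbb C(V)^\times$ *binomial* if the divisor of each $g(\lambda)$ is supported on cosets. Put $\mathbf Q^g=\bigoplus_\lambda\mathbb C[V]g(\lambda)\lambda$. It is a filtered algebra isomorphic to $\mathbf Q$.

**Lemma.** *Let $E\neq0$ be a $\mathbb C(V)\rtimes\Lambda$-module of finite dimension over $\mathbb C(V)$. There is a nonzero $u\in E$ such that $\dim\mathbf Q^g_ku=O(k^d)$ for every binomial cocycle $g$.*

*Proof.* Fix a basis of $E$. For a prime divisor $D\subset V$, let $E^0_D$ be its span over the local ring of $V$ at $D$. Call $D$ *bad* if $\lambda E_D^0\neq E^0_{\lambda D}$ for some $\lambda=\lambda_i^{\pm1}$. There are finitely many bad divisors.

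Fix $D$, with stabilizer $\Lambda'\subset\Lambda$, and put $\mathcal L(\lambda)=\lambda^{-1}E^0_{\lambda D}$. We have $\mathcal L(\lambda\lambda')=\lambda'^{-1}\mathcal L(\lambda)$ for $\lambda'\in\Lambda'$. We also have $\mathcal L(\lambda)=\mathcal L(\lambda\lambda_i^{\pm1})$ whenever $\lambda$ lies outside a tube of finite radius around $\Lambda'\otimes\mathbb R$. By 2.1, the rank of $\Lambda'$ is $d-1$ if $D$ is a coset, and at most $d-2$ otherwise.

Suppose that $D$ is not a coset. The complement of the tube is connected, so $\mathcal L$ is constant outside a slightly larger tube. Its value $E_D$ there is $\Lambda'$-stable. The lattices $E_D$ satisfy $\lambda E_D=E_{\lambda D}$, and $E_D=E_D^0$ for all but finitely many such $D$. Choose $u\neq0$, with coordinates in $\mathbb C[V]$, which lies in all the $E_D$. Then $g(\lambda)\lambda u\in E_D$ for all $g,\lambda,D$. So the poles of these vectors off the cosets are cleared by one fixed polynomial.

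Now replace the action of $\Lambda$ by its twist by $g$, and let $D$ be a coset. On each side of a tube, $\mathcal L$ is constant with a $\Lambda'$-stable value. The tube contains finitely many classes modulo $\Lambda'$. So the values of $\mathcal L$ all lie between two fixed lattices. Hence the order of the pole of $\lambda u$ along the divisors in $\Lambda D$ is bounded independently of $\lambda$.

For $|\lambda|\leq k$, such poles occur only on translates of bad divisors by elements of norm $O(k)$. There are $O(k)$ of these translates, because $\Lambda/\Lambda'$ has rank one. So the vectors $\lambda u$, $|\lambda|\leq k$, have a common denominator of degree $O(k)$.

Finally their coordinates have degree $O(k)$ in each $z_j^{\pm1}$, since the matrix of $\lambda$ is a product of $O(k)$ translates of fixed matrices. The estimate follows. ∎

**4.3.** Put $\pi_a=(1-\zeta x^{-a})|_V$ and $p(\lambda)=\prod_{a\in\Phi^+\setminus\lambda\Phi^+}\pi_a$ for $\lambda\in\Lambda$. A root which is moved by $\lambda$ is not constant on $V$, so $p(\lambda)\neq0$. The space $\mathbf Q'=\bigoplus_\lambda\mathbb C[V]p(\lambda)\lambda$ is a subalgebra of $\mathbf Q$.

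**Lemma.** *For $E,u$ as in 4.2, the $\mathbf Q'$-module $\mathbf Q'u$ has finite length.*

*Proof.* For a subset $\Theta\subset\Phi_0$ put $\Phi^+_\Theta=\{a\in\Phi^+\,;\,\bar a\in\Theta\}$ and
$$g_\Theta(\lambda)=\prod_{a\in\Phi_\Theta^+\setminus\lambda\Phi_\Theta^+}\pi_a\ \prod_{a\in\lambda\Phi_\Theta^+\setminus\Phi_\Theta^+}\pi_a^{-1}.$$
This is a binomial cocycle, and $p(\lambda)/g_\Theta(\lambda)\in\mathbb C[V]$. So $\mathbf Q'\subset\mathbf Q^{g_\Theta}$.

Let $t\in V$ be a closed point. For each $\alpha\in\Phi_0$, at most one root $a\in\alpha+\mathbb Z\delta$ has $\pi_a(t)=0$. Take $\Theta=\{\bar a\,;\,a\in\Phi^+,\ \pi_a(t)=0\}$. Then $p(\lambda)/g_\Theta(\lambda)$ is a unit at $t$ for every $\lambda$. So a $\mathbf Q'$-submodule $F\subset E$ has the same localization at $t$ as $\mathbf Q^{g_\Theta}F$.

It follows that a strict inclusion $F'\subsetneq F$ in $\mathbf Q'u$ gives a strict inclusion $\mathbf Q^{g_\Theta}F'\subsetneq\mathbf Q^{g_\Theta}F$ for some $\Theta$. There are finitely many $\Theta$, and each $\mathbf Q^{g_\Theta}u$ has finite length by 4.1 and 4.2. ∎

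**4.4. Theorem.** *A simple $\mathbf A$-module $M$ of finite rank whose weights are cosets contains a simple $H$-submodule.*

*Proof.* Let $V$ be a weight, and put $E=\{u\in M_V\,;\,\mathfrak m_Vu=0\}$. For $\lambda\in\Lambda_V$, the element $\varphi_\lambda\in H$ acts on $E$ by $p(\lambda)\lambda$. By Lemma 4.3, $E$ contains a simple $\mathbf Q'$-submodule $F$.

Let $M'\neq0$ be an $H$-submodule of $M$. Then $M'\cap F$ is $\mathbf Q'$-stable, and it is nonzero by (3.4.1). So $F\subset M'$. Therefore $HF$ is simple. ∎

## 5. Holonomic modules

We identify finite rank with holonomicity. The statement is in 5.1, and the proof in 5.2–5.4.

**5.1.** Let $L$ be a simple $H$-module, let $M=\tilde L$, and let $V$ be a weight. Put $\Sigma=\{y\in W\,;\,M_{yV}\neq0\}$. By Lemma 3.3.(i), the alcoves $y^{-1}C$, $y\in\Sigma$, fill a set of $V$-clans. Let $m$ be the largest dimension of the recession cone of one of these clans.

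**Theorem.** *We have $\operatorname{GKdim}(H/\operatorname{Ann}L)=2m$. If $M$ has finite rank then $\operatorname{GKdim}L=m$. Otherwise $\operatorname{GKdim}L\geq m+1$. In particular, $L$ is holonomic if and only if $\tilde L$ has finite rank.*

Replacing $V$ by a conjugate weight, we assume that the clan of $C$ has an $m$-dimensional recession cone. Let $d$, $\Lambda$, $E$ be as in Section 4.

**5.2.** Fix a basis of $X$, and let $R_k$ be the span of the monomials with exponents in $[-k,k]$. Let $H_k$ be the filtration of $H$ defined by the generators $t_i$ and $R_1$. Put
$$\Delta_k=\prod_{\alpha\in\Phi_0,\ |j|\leq k}(1-x^{\alpha+j\delta}),\qquad\Delta_V=\prod_{a\in\Phi_V}(1-x^a).$$

**Lemma.** *If $h=\sum_yyh_y\in H_k$, with $h_y\in K$, then $h_y=0$ for $\ell(y)>k$, and $\Delta_{k'}h_y\in R_{O(k)}$ for some $k'=O(k)$ depending only on $k$.*

*Proof.* By (2.2.2), $h_y$ has degree $O(k)$ in each coordinate and its inverse, and its poles lie on $\Delta_{k'}=0$. It remains to see that they are simple.

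Let $D$ be a component of the divisor $x^a=1$. Then $W_D=\{1,s_a\}$. By Lemma 3.3.(ii) for the orbit of $D$, the operator $h_y+s_ah_{ys_a}$ preserves $O_D$. Applying it to $1$ and $x^a$ gives $(x^a-x^{-a})h_y\in O_D$. ∎

**5.3. Lower bounds.** Let $\Lambda^+\subset Y$ be the monoid of lattice points opposite to the recession cone of the clan of $C$. It has rank $m$ and contains $\Lambda$. For $\lambda,\lambda'\in\Lambda^+$, the element $\varphi_\lambda\in H_{O(|\lambda|)}$ acts on $M_{\lambda'V}$ as $\lambda$ times a unit, hence injectively. By (3.4.1) we may fix a nonzero $u\in L\cap E$.

Let $\rho(k)$ be the dimension over $\mathbb C(V)$ of the span of the $\lambda u$ with $\lambda\in\Lambda$, $|\lambda|\leq k$. If $M$ does not have finite rank, then $\rho$ is unbounded by Lemma 3.6.(ii), so it grows at least linearly.

The elements of $\Lambda^+$ of norm $\leq k$ represent at least $ck^{m-d}$ classes modulo $\Lambda$, for some $c>0$. In each of the corresponding spaces $M_{\lambda V}$, the vectors $x^\mu\varphi_{\lambda\lambda'}u$ with $\lambda'\in\Lambda$ and $|\mu|,|\lambda'|\leq k$ span a space of dimension at least $c'k^d\rho(k)$. This gives the two lower bounds for $\operatorname{GKdim}L$.

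Next suppose that $\sum_{\lambda\in\Lambda^+}\varphi_\lambda f_\lambda$ kills $L$, with $f_\lambda\in R$. Put $u'=\varphi_{\lambda'}u$ with $\lambda'\in\Lambda^+$. Then $\sum_\lambda\lambda(g)\varphi_\lambda f_\lambda u'=0$ for all $g\in R$. Separating the weights and using the independence of characters, we get $f_\lambda u'=0$ for each $\lambda$.

So $f_\lambda$ vanishes on $\bigcup_{\lambda'\in\Lambda^+}\lambda'V$, whose closure is a coset of dimension $m$. Hence $\operatorname{GKdim}(H/\operatorname{Ann}L)\geq2m$.

**5.4. Upper bounds.** A clan lies within bounded distance of the span of its recession cone. So $\Sigma$ is contained in a finite union of sets $y_i\Lambda_i$, where $\Lambda\subset\Lambda_i\subset Y$ and $\operatorname{rank}\Lambda_i\leq m$. This has two consequences. The elements of $\Sigma$ of length $\leq k$ form $O(k^{m-d})$ classes modulo $\Lambda$. Each weight of $M$ lies in one of finitely many cosets $Z_i$ of dimension $\leq m$.

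*Claim 1. If $M$ has finite rank then $\operatorname{GKdim}L\leq m$.*

By Lemma 4.2 and (3.4.1), choose a nonzero $u\in L\cap E$ with $\dim\mathbf Q_ku=O(k^d)$. By Lemma 3.3.(iii) there are finitely many distinct right $R$-modules
$$D(y,V)\cap\bigoplus_{w\in W_V}w\Delta_V^{-1}R.$$
The Rees algebra of $R$ is Noetherian. So each of them has finitely many generators $b$ such that its elements of degree $\leq k$ lie in $\sum_bbR_k$.

Let $h\in H_k$. Then $hu=\sum_yy\theta_yu$, where $y\in\Sigma$ runs over representatives modulo $W_V$ of length $\leq k$, and $\theta_y=\sum_{w\in W_V}wh_{yw}$. Write $y=y_0\lambda$, where $y_0$ is a fixed shortest element of $y\Lambda$. Then $y\theta_yu=y_0\theta'\lambda u$, with $\theta'=\lambda\theta_y\lambda^{-1}\in D(y_0,V)$ and $|\lambda|=O(k)$.

Put $\Delta'=\Delta_{k''}/\Delta_V\in O_V^\times$ for a large enough $k''=O(k)$. By Lemma 5.2, $\theta'\Delta'\in\sum_bbR_{O(k)}$. Hence
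$$H_ku\subset\sum_{y_0,b}y_0b\,\Delta'^{-1}\mathbf Q_{O(k)}u.$$
The right hand side has dimension $O(k^{m-d}k^d)$.

*Claim 2. $\operatorname{GKdim}(H/\operatorname{Ann}L)\leq2m$.*

Let $N_0$ be as in Lemma 3.6. By the Artin–Rees lemma and Lemma 3.3.(iii), there is one integer $N_1$ such that, for all $y$ and all $V'\in\mathbf o$,
$$D(y,V')\cap\bigoplus_{w\in W_{V'}}w\Delta_{V'}^{-1}\mathfrak m_{V'}^{N_1}\ \subset\ D(y,V')\mathfrak m_{V'}^{N_0}.$$
So $h\in H_k$ kills $M$ provided that, for all $y,i,j$, the derivatives of order $<N_1$ of $\Delta_{k'}h_y$ along invariant vector fields vanish on $Z_i\cap y^{-1}Z_j$. We count these linear conditions.

Fix $i,j,\bar y$. Let $S_i,S_j$ be the subtori underlying $Z_i,Z_j$, and put $r=\dim(S_i\cap\bar y^{-1}S_j)$. Each $y$ imposes $O(k^r)$ conditions. The set $Z_i\cap y^{-1}Z_j$ is empty unless the translation part of $y$ lies in a fixed class modulo a lattice of rank $\dim S_i+\dim S_j-r$. The total is $O(k^{2m})$. This completes the proof of Theorem 5.1. ∎

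## 6. Induced modules

Tempered data are defined in 6.1–6.2 and induced in 6.3. They classify the simple $\mathbf A$-modules by 6.4.

**6.1.** Fix a homomorphism $v:\mathbb C^\times\to\mathbb Q$ such that $v(\tau)=1$, and $v(\zeta)\neq0$ if $\zeta$ is not a root of unity. It induces a $W$-equivariant map $v:T\to\mathfrak a$. For a coset $V$ put $\mathfrak a_V=v(V)+\Lambda_V\otimes\mathbb R$. A root $a$ is constant on this affine subspace if and only if $x^a$ is constant on $V$.

Call an affine subspace $B\subset\mathfrak a$ *standard* if $B\cap\bar C$ has nonempty interior in $B$. Every affine subspace has a standard conjugate. If $B$ is standard, the roots vanishing on $B$ form $\Phi_J$, where $J=\{i\,;\,a_i|_B=0\}$. The stabilizer of $B$ is $W(B)=W_J\rtimes N$, where $N=W(B)\cap W^J$ permutes the $a_j$, $j\in J$. Let $\mathfrak a_J$ be the span of the $a_j^\vee$. Put $C_J=\{p\in\mathfrak a\,;\,a_j(p)\geq0,\ \forall j\in J\}$.

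Let $\mathbf b$ be a $W(B)$-orbit of cosets $V$ such that $\mathfrak a_V=B+\xi_V$ with $\xi_V\in\mathfrak a_J$. It is finite. The vector $\xi_V$ is rational and orthogonal to $B$, and its length $r$ depends only on $\mathbf b$. We call $V$ *tempered* if $\xi_V\in-\sum_{j\in J}\mathbb R_{\geq0}a_j^\vee$. Put $\mathbf o=W\mathbf b$ and $1_{\mathbf b}=\sum_{V\in\mathbf b}1_V$.

**Lemma.** *(i) If $y\in W^J$ and $yB$ is standard, then $y1_{\mathbf b}$ and $y^{-1}1_{y\mathbf b}$ lie in $\mathbf A$.*

*(ii) If $V$ is tempered, the points of $C_J$ at distance $\leq r$ from $\mathfrak a_V$ are exactly the points of $B$.*

*Proof.* A $V$-singular root is constant on $B$. If it is nonzero on $B$, it has the same sign on $C$ and $y^{-1}C$, because both closures meet $B$. If it lies in $\Phi_J$, the same holds because $y\in W^J$. So (i) follows from Lemma 3.3.(i).

For $p\in C_J$ and $b\in B$ we have $(p-b,\xi_V)\leq0$. Hence $|p-b-\xi_V|^2\geq|p-b|^2+r^2$, which gives (ii). ∎

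**6.2.** Put $\mathbf A_J=\bigoplus_{w\in W_J}t_w\mathbf S1_{\mathbf b}$. Since $yt_ay^{-1}=t_{ya}$, the group $N$ normalizes this algebra. By Lemma 6.1.(i), $\mathbf A_{\mathbf b}=\mathbf A_J\rtimes N$ is a subalgebra of $1_{\mathbf b}\mathbf A1_{\mathbf b}$. An $\mathbf A_{\mathbf b}$-module is *tempered* if all its weights are.

A *datum* is a triple $(B,\mathbf b,\sigma)$, where $\sigma$ is a simple tempered $\mathbf A_{\mathbf b}$-module up to isomorphism. An element $y$ as in Lemma 6.1.(i) transports it to a datum $(yB,y\mathbf b,y\sigma)$. We call these two data *conjugate*.

**6.3.** Put $\mathbf I(\sigma)=\mathbf A1_{\mathbf b}\otimes_{\mathbf A_{\mathbf b}}\sigma$.

**Lemma.** *Let $\sigma$ be tempered. Each weight of $\mathbf I(\sigma)$ has the form $wV$, with $w\in W^J$ and $V$ a weight of $\sigma$. Moreover $1_{\mathbf b}\mathbf I(\sigma)=\sigma$.*

*Proof.* Put $\mathbf I'=\mathbf A1_{\mathbf b}\otimes_{\mathbf A_J}\sigma=\bigoplus_{w\in W^J}t_w\otimes\sigma$. The filtration by $\ell(w)$ is $\mathbf S$-stable. Its graded pieces are sums of twists of $\sigma$ by elements $w\in W^J$. This gives the first assertion.

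Suppose that $wV\in\mathbf b$, with $w\in W^J$ and $V$ a weight of $\sigma$. The set $w^{-1}(B\cap\bar C)$ lies in $C_J$, and its points are at distance $r$ from $\mathfrak a_V$. By Lemma 6.1.(ii) it lies in $B$. So $wB=B$, and $w\in N$. Together with the last part of Lemma 3.3.(i), this gives
$$1_{\mathbf b}\mathbf I'=\bigoplus_{y\in N}y\otimes\sigma.$$
The group $N$ acts on the $\mathbf A$-module $\mathbf I'$ by $h\otimes u\mapsto hy^{-1}\otimes yu$, and $\mathbf I(\sigma)$ is the module of coinvariants. The summands above are permuted simply transitively. So $1_{\mathbf b}\mathbf I(\sigma)=\sigma$. ∎

If $\sigma$ is simple, it follows that $1_{\mathbf b}$ kills every proper submodule of $\mathbf I(\sigma)$. So $\mathbf I(\sigma)$ has a unique simple quotient $M(\sigma)$, and $1_{\mathbf b}M(\sigma)=\sigma$.

**6.4. Theorem.** *The map $(B,\mathbf b,\sigma)\mapsto M(\sigma)$ is a bijection from conjugacy classes of data to isomorphism classes of simple $\mathbf A$-modules, where $\mathbf o$ runs over the orbits of cosets.*

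*Proof.* For a simple module $M$ and $V\in\mathbf o$, let $\mathcal Z_V$ be the union of the closed alcoves $w^{-1}\bar C$ such that $M_{wV}\neq0$. It is a union of closed $V$-clans, and $\mathcal Z_{yV}=y\mathcal Z_V$.

*Claim 1. The map is surjective.*

The set $\mathcal Z_V$ is closed and stable under $\Lambda_V\otimes\mathbb R$. So its distance $r$ to $\mathfrak a_V$ is attained at some $\nu\in\mathcal Z_V$. Put $B=\nu+\Lambda_V\otimes\mathbb R$. Moving $\nu$ in $B$, we may assume that each root vanishing at $\nu$ vanishes on $B$. After conjugation we may assume that $\nu\in\bar C$ and $M_V\neq0$. Then $B$ is standard. Put $\mathbf b=W(B)V$.

For $V'\in\mathbf b$ write $\mathfrak a_{V'}=B+\xi$, with $\xi\perp B$ and $|\xi|=r$. If $V'$ is a weight of $M$, then $\mathfrak a_{V'}$ is at distance $\geq r$ from $\bar C$. So $\nu$ is the point of $\bar C$ nearest to $\nu+\xi$. This means that $\xi\in-\sum_{j\in J}\mathbb R_{\geq0}a_j^\vee$.

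Thus $\mathbf b$ is as in 6.1, and $\sigma=1_{\mathbf b}M$ is tempered. If $\sigma'\subset\sigma$ is a nonzero submodule, then $M$ is a quotient of $\mathbf I(\sigma')$, so $\sigma'=\sigma$ by Lemma 6.3. Hence $\sigma$ is simple and $M=M(\sigma)$.

*Claim 2. Two data give isomorphic modules if and only if they are conjugate.*

Let $M=M(\sigma)$. For $y$ as in Lemma 6.1.(i), the element $y1_{\mathbf b}$ identifies $1_{y\mathbf b}M$ with $y\sigma$. So $M\simeq M(y\sigma)$.

Conversely, let $V$ be a weight of $\sigma$. If $M_{yV}\neq0$, then Lemma 6.3 gives $y=wz\gamma$, with $w\in W^J$, $z\in W(B)$, $\gamma\in\Gamma_V$ and $zV$ tempered. So $y^{-1}\bar C\subset\gamma^{-1}z^{-1}C_J$. By Lemma 6.1.(ii), the set of points of $\mathcal Z_V$ nearest to $\mathfrak a_V$ contains $B\cap\bar C$ and is contained in $\Gamma_VB$.

Let $(B',\mathbf b',\sigma')$ be another datum for $M$, and let $yV$ be a weight of $\sigma'$. Then $y^{-1}(B'\cap\bar C)$ consists of such nearest points. So $y^{-1}B'=\gamma B$ for some $\gamma\in\Gamma_V$, since these subspaces are parallel. Replace $y$ by the element of $W^J$ in $y\gamma W_J$. Then $yB=B'$ and $y\mathbf b=\mathbf b'$. Hence $\sigma'=1_{\mathbf b'}M\simeq y\sigma$. ∎

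Combining this with 3.4–3.6, 4.4 and 5.1 gives the following.

**Corollary.** *For any $\zeta\in\mathbb C^\times$, the simple $H$-modules inject into the conjugacy classes of data. The holonomic ones correspond bijectively to the classes such that $\sigma$ has finite length over $\mathbf S$.*

## 7. Tempered modules and the classification

In this section $\zeta$ is not a root of unity. The data are reduced to affine Hecke algebras in 7.1–7.3 and listed in 7.4–7.5. The main theorem is in 7.6.

**7.1.** Fix a logarithm of $\zeta$, and define $\epsilon:\mathbb Q\to\mathbb C^\times$ by $\epsilon(q)=\zeta^{q/v(\zeta)}$. Then $v\circ\epsilon$ is the identity. We also write $\epsilon$ for the induced map from the rational cocharacters of a torus to that torus.

For $V\in\mathbf b$ put $U_V=\epsilon(-\xi_V)V$. This is a coset with $\mathfrak a_{U_V}=B$, and $V\mapsto U_V$ commutes with conjugation. We have $\Phi_{U_V}\subset\Phi_J$. Moreover
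$$\text{each $V$-singular root in }\Phi_J\text{ lies in }\Phi_{U_V},\tag{7.1.1}$$
because the value of $x^a$ on $U_V$ then belongs to $\epsilon(\mathbb Q)\cap\ker v=\{1\}$.

In each $W$-orbit of cosets choose a representative $U$ such that $\mathfrak a_U$ is standard. A datum is *over $U$* if $U=U_V$ for some $V\in\mathbf b$. Each datum is conjugate to a datum over exactly one of the representatives. That datum is unique, because $N$ acts on $\mathbf A_{\mathbf b}$ by inner automorphisms.

For any coset $U$, let $\Pi_U$ be the basis of $\Phi_U\cap\Phi^+$, and let $\Omega_U\subset\Gamma_U$ be its stabilizer. Then $\Gamma_U=W_U\rtimes\Omega_U$.

**7.2.** Fix a representative $U$ and an orbit $\mathbf b$ over $U$. For $U'\in W(B)U$ put $e_{U'}=\sum_{U_V=U'}1_V$. The $V\in\mathbf b$ with $U_V=U$ are the cosets $\epsilon(\xi)U$, where $\xi$ runs over a $\Gamma_U$-orbit $\Xi$ of rational points of $\mathfrak a_J$. Choosing $\mathbf b$ is the same as choosing $\Xi$.

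**Lemma.** *(i) The algebra $\mathbf A_{\mathbf b}$ is a matrix algebra over $e_U\mathbf A_{\mathbf b}e_U$. The latter is generated by $\mathbf Se_U$, $\Omega_Ue_U$ and the elements $t_be_U$, $b\in\Pi_U$.*

*(ii) A module $\sigma$ is tempered if and only if $\xi_V\in-\sum_{b\in\Pi_U}\mathbb Q_{\geq0}b^\vee$ for each weight $V$ of $e_U\sigma$.*

*Proof.* Say that $y\in W(B)$ is *positive* for $U'$ if $y\Pi_{U'}=\Pi_{yU'}$. In this case $ye_{U'}\in\mathbf A_{\mathbf b}$. Indeed, write $y=zw$ with $z\in N$ and $w\in W_J$. The roots separating $C$ from $w^{-1}C$ lie in $\Phi_J\setminus\Phi_{U'}$, so Lemma 3.3.(i) applies by (7.1.1). Each $U'$ is the image of $U$ by a positive element, and these elements provide matrix units.

If $a_j\notin\Phi_{U'}$, then $s_j$ is positive for $U'$, and $t_je_{U'}\in\mathbf Se_{U'}+\mathbf Ss_je_{U'}$. So $\mathbf A_{\mathbf b}$ is generated by $\mathbf S1_{\mathbf b}$, the positive elements, and the $t_je_{U'}$ with $a_j\in\Pi_{U'}$. Hence $e_U\mathbf A_{\mathbf b}e_U$ is generated by $\mathbf Se_U$, $\Omega_Ue_U$, and those $t_be_U$, $b\in\Pi_U$, for which some positive $y$ maps $b$ to a root $a_j$.

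As $y$ runs over the elements positive for $U$, the sets $y^{-1}C_J$ run over the closed chambers of $\Phi_J$ contained in the dominant chamber of $\Phi_U$. They cover it. So each $b\in\Pi_U$ is a wall of one of them, which proves (i).

The weights of $\sigma$ are the $yV$, with $y$ positive for $U$ and $V$ a weight of $e_U\sigma$. Such a weight is tempered if and only if $\xi_V$ pairs nonpositively with the recession cone of $y^{-1}C_J$. So (ii) follows from the same covering. ∎

**7.3.** Let $G_U$ be the simply connected semisimple group with root system $\Phi_U$ and maximal torus $T_U=\mathbb Z\Phi_U^\vee\otimes\mathbb C^\times$. Let $H_U$ be its affine Hecke algebra with parameter $\zeta$. It is generated by $\mathbb C[T_U]$ and the $t_b$, $b\in\Pi_U$, with the relations of 2.2. The group $\Omega_U$ acts on it by diagram automorphisms.

Call an $H_U$-module *real tempered* if it is locally finite over $\mathbb C[T_U]$, with all weights in $\epsilon(-\sum_b\mathbb Q_{\geq0}b^\vee)$.

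**Lemma.** *The data over $U$ correspond bijectively to the simple modules over $(\mathbb C(U)\otimes H_U)\rtimes\Omega_U$ which are real tempered over $H_U$. Finite length over $\mathbf S$ corresponds to finite dimension over $\mathbb C(U)$.*

*Proof.* By Lemma 7.2.(ii) we may assume that $\Xi$ lies in the span of $\Phi_U^\vee$. Let $S'\subset T$ be the subtorus whose cocharacters are those orthogonal to $\Lambda_U$ and $\Phi_U^\vee$. The product map
$$U\times T_U\times S'\to T$$
is étale and $\Gamma_U$-equivariant. The group $W_U$ acts trivially on the first and third factors. For $b\in\Phi_U$, the function $x^b$ pulls back to the corresponding root of $T_U$.

The map takes $U\times\{\epsilon(\xi)\}\times\{1\}$ isomorphically onto $V=\epsilon(\xi)U$. So it identifies the completion of $O_V$ with that of $\mathbb C(U)\otimes\mathbb C[T_U\times S']$ at the point $(\epsilon(\xi),1)$. These identifications commute with $\Gamma_U$ and with the operators $\partial_b$.

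The $t_b$ satisfy the braid and quadratic relations of $W_U$. By triangularity, their products $t_w$, $w\in W_U$, give a basis $(t_w\omega)$, $\omega\in\Omega_U$, of $e_U\mathbf A_{\mathbf b}e_U$ over $\mathbf Se_U$. So an $e_U\mathbf A_{\mathbf b}e_U$-module is the same as a module over
$$(\mathbb C(U)\otimes H_U\otimes\mathbb C[S'])\rtimes\Omega_U$$
which is locally finite over $\mathbb C[T_U\times S']$, with weights in $\epsilon(\Xi)\times\{1\}$.

The vectors killed by the ideal of $1\in S'$ form a nonzero submodule. So this ideal kills any simple module. Conversely, the weights of a simple module as in the statement lie in a single $\Gamma_U$-orbit. Now apply Lemma 7.2. ∎

**7.4.** We use the following result of Kazhdan and Lusztig [KL, Theorems 7.12 and 8.2].

*The simple $H_U$-modules are naturally labelled by the $G_U$-conjugacy classes of triples $(s,e,\chi)$. Here $s$ is semisimple, $e$ is nilpotent, $\operatorname{ad}_se=\zeta e$, and $\chi$ is an irreducible representation of the component group of the centralizer of $(s,e)$ which occurs in the homology of the variety $\mathcal B^s_e$ of Borel subalgebras fixed by $s$ and containing $e$. The weights of the module are conjugate to $s$. Write $s=s_\phi\,\phi(\zeta^{1/2})$, where $\phi$ is the cocharacter of an $\mathfrak{sl}_2$-triple through $e$ centralized by $s_\phi$. For a homomorphism $v':\mathbb C^\times\to\mathbb R$ with $v'(\zeta)>0$, the module is $v'$-tempered if and only if $v'$ vanishes on the eigenvalues of $\operatorname{ad}_{s_\phi}$.*

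Here $v'$-tempered means that $v'$ maps all the weights into the cone $\pm\sum_b\mathbb R_{\geq0}b^\vee$, with a sign fixed by conventions. The sign does not matter to us, because the Iwahori–Matsumoto involution inverts the weights and commutes with diagram automorphisms.

Take $v'=\pm v$ and $\zeta^{1/2}=\epsilon(v(\zeta)/2)$. Since $v$ is injective on $\epsilon(\mathbb Q)$, a tempered module has its weights in the image of $\epsilon$ if and only if $s_\phi=1$. The remaining data $(e,\chi)$ are then the *Springer pairs* of $G_U$, which label the irreducible representations of $W_U$.

We obtain a bijection $(e,\chi)\mapsto\pi_{e,\chi}$ from the conjugacy classes of Springer pairs to the simple real tempered $H_U$-modules. By naturality it commutes with diagram automorphisms. Let $\Omega_{U,e,\chi}\subset\Omega_U$ be the stabilizer of the class of $(e,\chi)$. It contains $\Lambda_U$.

**7.5. Lemma.** *The module $\pi_{e,\chi}$ extends to $H_U\rtimes\Omega_{U,e,\chi}$. Fix one extension for each $\Omega_U$-orbit of pairs. Then the simple modules in Lemma 7.3 are the modules*
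$$\operatorname{Ind}_{\Omega_{U,e,\chi}}^{\Omega_U}(E\otimes\pi_{e,\chi}),$$
*where $E$ is a simple $\mathbb C(U)\rtimes\Omega_{U,e,\chi}$-module. The triple $(e,\chi,E)$ is unique up to conjugacy.*

*Proof.* The algebra $H_U$ and the module $\pi_{e,\chi}$ are tensor products over the irreducible components of $\Phi_U$. So the stabilizer of $\pi_{e,\chi}$ in the group of all diagram automorphisms is a product of wreath products $D_i\wr\mathfrak S_{n_i}$, with $D_i\subset\mathfrak S_3$. Since $H^2(D_i,\mathbb C^\times)=0$, each tensor factor extends to $D_i$. The groups $\mathfrak S_{n_i}$ act by permuting the factors. This gives the extension.

A simple module as in Lemma 7.3 is a union of finite dimensional $H_U$-modules. Its $H_U$-socle is a nonzero submodule, so it is semisimple over $H_U$. The rest is Clifford theory, with $E$ the multiplicity space of $\pi_{e,\chi}$. ∎

**7.6.** A *Langlands parameter* is a quadruple $(U,e,\chi,E)$, where $U\subset T$ is a coset, $(e,\chi)$ is a Springer pair of $G_U$, and $E$ is a simple $\mathbb C(U)\rtimes\Omega_{U,e,\chi}$-module. Parameters are taken up to isomorphism of $E$, conjugation by $G_U$, and transport by the elements $w\in W$ with $w\Pi_U=\Pi_{wU}$.

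Given a simple $H$-module $L$, we apply 6.4, 7.3 and 7.5 to $\tilde L$. This is possible by Lemma 3.5. The result is the *parameter of $L$*.

**Theorem.** *Let $\tau,\zeta\in\mathbb C^\times$ have infinite order.*

*(i) Two simple $H$-modules with the same parameter are isomorphic.*

*(ii) The simple holonomic $H$-modules correspond bijectively to the Langlands parameters such that $E$ is finite dimensional over $\mathbb C(U)$.*

*(iii) A simple module is integrable if and only if $\dim U=0$. It is holonomic whenever $\dim U\leq1$. In particular, if $n=1$ then all simple $H$-modules correspond bijectively to all Langlands parameters.*

*Proof.* By 7.1, 7.3 and 7.5, the conjugacy classes of data are in bijection with the parameters, and finite length corresponds to $\dim E<\infty$. So (i) and (ii) follow from Corollary 6.4.

The associated primes of $L$ have dimension $\dim U$. This gives the first assertion in (iii). The module $E$ is a finite sum of simple $\mathbb C(U)\rtimes\Lambda_U$-modules. If $\dim U\leq1$, this ring is either $\mathbb C$ or a skew Laurent polynomial ring in one variable over a field. So its simple modules are finite dimensional. ∎

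**Remarks.** (i) Lemma 7.5 also applies with $\mathbb CW_U$ in place of $H_U$. So a parameter is the same as a $W$-orbit of pairs $(U,F)$, with $F$ a simple $\mathbb C(U)\rtimes\Gamma_U$-module. For $\zeta=1$ we have $\mathbf A=\mathbf S\rtimes W$, and the simple $\mathbf A$-modules are given by the same pairs. Thus 4.4, 5.1 and 7.6 give a bijection between the simple holonomic modules of $H_{\tau,\zeta}$ and those of $R\rtimes W$. For $U=T$ we have $F=\tilde L=K\otimes_RL$ in both cases.

(ii) The algebra of [V] is the skew Laurent extension $\mathbf H=\bigoplus_jHx_{\omega_0}^j$. Conjugation by $x_{\omega_0}$ is an automorphism of $H$, so it permutes the simple holonomic modules. By Clifford theory, a simple $\mathbf H$-module containing a simple holonomic $H$-module is given by an orbit of this permutation, together with a scalar in $\mathbb C^\times$ if the orbit is finite. This class contains all the simple integrable $\mathbf H$-modules. Indeed such a module is a quotient of $H\otimes_R\mathbb C_t$ for a point $t\in T$, and the latter has finite length by Lemma 3.3.(i), since its weight spaces are finite dimensional and there are finitely many clans.

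## 8. The non-holonomic case

Assume that $n\geq2$. In 8.1 we construct a large simple module over a quantum torus. In 8.2 we use it to show that the bijection in Remark 7.6.(i) does not extend to all simple modules in a way compatible with the parameters.

**8.1.** Choose a basis $\mu_1,\dots,\mu_n$ of $X$ such that some root $\alpha$ is a positive multiple of $\mu_1$. Put $x_i=x^{\mu_i}$, and let $y_i\in Y$ satisfy $y_ix_j=\tau^{\delta_{ij}}x_jy_i$. Let $\mathbf C$ be the Noetherian domain generated by $x_1^{\pm1},x_2^{\pm1},y_2^{\pm1}$. Put
$$Q=1+(1+x_1)x_2+(2+x_1)y_2.$$
Let $y_1$ act on the skew field of fractions of $\mathbf C$ by $f\mapsto y_1(f)Q$. Let $P$ be the $\mathbf C[y_1^{\pm1}]$-submodule generated by $u=1$. Then $y_1u=Qu$, and $P$ is the increasing union of the free $\mathbf C$-modules $\mathbf Cy_1^{-j}u$.

**Lemma.** *The module $P$ is simple.*

*Proof.* Let $\bar u$ be the image of $u$ in a proper quotient $\bar P$. Applying a power of $y_1$ to an element of the kernel, we see that a nonzero element of $\mathbf C$ kills $\bar u$. Put $\Bbbk=\mathbb C(x_1)$. Extend scalars from $\mathbb C[x_1^{\pm1}]$ to $\Bbbk$, and put $L=\mathbf C_\Bbbk\bar u\subset\bar P_\Bbbk$.

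Suppose that $L\neq0$. It has linear growth over $\Bbbk$, hence finite length by Lemma 4.1. The submodule $y_1L=\mathbf C_\Bbbk Q\bar u$ has the same length. So $y_1L=L$.

The monomials $1,x_2,y_2$ span a triangle. To each side we attach a valuation on $\mathbf C_\Bbbk$, a monomial $z$ of valuation zero, and a scalar $c\in\Bbbk$ such that the initial part of $Q$ is a monomial times $z-c$:

| valuation | $z$ | $c$ |
|---|---|---|
| exponent of $y_2$ | $x_2$ | $-1/(1+x_1)$ |
| exponent of $x_2$ | $y_2$ | $-1/(2+x_1)$ |
| minus the total degree | $x_2^{-1}y_2$ | $-(1+x_1)/(2+x_1)$ |

Fix a side. Let $\mathbf V^j$ be the span of the monomials of valuation $\geq j$. Since $\bar u$ has a nonzero annihilator, there is a monic polynomial $\beta$ over $\Bbbk$ of least degree with $\beta(z)\bar u\in\mathbf V^1\bar u$.

*Claim 1. $\beta(c)\neq0$.*

We have $\beta(\tau^{\pm j}z)\mathbf V^j\bar u\subset\mathbf V^{j+1}\bar u$, with a sign depending only on the side. Choose $r$ such that $y_1\bar u\in\mathbf V^{-r}\bar u$ and $\bar u\in\mathbf V^{-r}y_1\bar u$. Then $\prod_{|j|\leq r}\beta(\tau^jz)$ maps $y_1\bar u$ into $\mathbf V^1y_1\bar u$. So this product is divisible by $y_1(\beta)$.

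Thus $y_1$ preserves the finite set of classes modulo $\tau^{\mathbb Z}$ of the roots of $\beta$ in $\Bbbk^\times$. So each such root is a monomial in $x_1$, and $c$ is not one.

Let $F_j$ be the $\Bbbk$-span of the $x_2^ay_2^b$ with $a,b\geq0$ and $a+b\leq j$. The Rees algebra $\mathcal R=\bigoplus_jF_j$ is a quantum polynomial ring on the three degree one elements $1,x_2,y_2$. Put
$$\mathcal N=\bigoplus_j\mathcal N_j,\qquad\mathcal N_j=F_j\bar u/F_{j-1}Q\bar u.$$
This is a cyclic $\mathcal R$-module.

*Claim 2. Each of the three generators $\vartheta$ maps $\mathcal N_j$ onto $\mathcal N_{j+1}$ for large $j$.*

The module $\mathcal N/\vartheta\mathcal N$ is a quotient of $\mathcal R/(\mathcal R\vartheta+\mathcal RQ)$. The latter is one dimensional in each degree, and every monomial in the two other generators has a nonzero image in it.

Take the side opposite to $\vartheta$, and an element of $\beta(z)+\mathbf V^1$ killing $\bar u$. Multiply it on the left by a monomial $g$, so that it lies in some $F_j$ with its initial part on that side. Its image in $\mathcal R/(\mathcal R\vartheta+\mathcal RQ)$ is $\beta(c)g$, which is nonzero by Claim 1. So $\mathcal N/\vartheta\mathcal N$ vanishes in large degrees.

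By Claim 2 the three generators act bijectively in large degrees. Their ratios give two invertible $\tau$-commuting operators on the finite dimensional space $\mathcal N_j$. So $\mathcal N_j=0$ for large $j$.

On the other hand, $F_{j-1}Q\bar u=y_1F_{j-1}\bar u$ has the same dimension as $F_{j-1}\bar u$. Hence $F_j\bar u=F_{j-1}\bar u$. This is a nonzero finite dimensional space on which $x_2,y_2$ act invertibly, which is impossible. So $L=0$.

Thus $\bar u$ is a finite sum of generalized eigenvectors of $x_1$. The operator $Q$ preserves the eigenspaces, while $y_1$ is injective and multiplies the eigenvalues by $\tau^{-1}$. So the relation $y_1\bar u=Q\bar u$ forces $\bar u=0$. ∎

**8.2. Proposition.** *Assume that $n\geq2$ and $\zeta\notin\tau^{\mathbb Z}$. There is a simple $K\rtimes W$-module $F$ which contains a simple $H_{\tau,1}$-submodule but no simple $H_{\tau,\zeta}$-submodule. So the parameter $(T,F)$ occurs for $H_{\tau,1}$ and does not occur for $H_{\tau,\zeta}$.*

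*Proof.* The $R\rtimes Y$-module $P'=P\otimes\mathbb C[x_3^{\pm1},\dots,x_n^{\pm1}]$ is simple and $R$-torsion free. So $F_0=K\otimes_RP'$ is simple over $K\rtimes Y$. The induced module $F_1=\bigoplus_{w\in W_0}wF_0$ is semisimple of finite length over $K\rtimes W$.

Each simple summand of $F_1$ contains a copy of $P'$. The $W_0$-translates of this copy span an $R\rtimes W$-module of finite length. So each summand contains a simple $H_{\tau,1}$-module.

Suppose that each summand also contains a simple module over $H=H_{\tau,\zeta}$. The sum of these modules spans $F_1$ over $K$, so it contains $fu$ for some nonzero $f\in R$. It lies in every $H$-submodule which spans $F_1$. Therefore
$$fu\in Hgu\quad\text{for all nonzero }g\in R.\tag{8.2.1}$$

Let $a=-\alpha+j\delta$ with $j\geq1$, and let $D=\{x_1=c\}$ be a component of the divisor $x^a=\zeta$. Choose $j$ so that $f\in O_D^\times$ and $c\neq-2$. Write $h\in H$ as $\sum_wh_ww$. We claim that $h_w\in O_D$ for all $w$, and that $h_w\in\mathfrak m_D$ if $w^{-1}a<0$.

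Indeed, no function $1-x^b$ vanishes on $D$, since $\zeta\notin\tau^{\mathbb Z}$. If $w^{-1}a>0$ and $(ws_i)^{-1}a<0$, then $wa_i=a$, and the coefficient of $ws_i$ in $wt_i$ is $c_a\in\mathfrak m_D$. So both conditions are preserved by right multiplication by $R$ and by the $t_i$.

Take $g=\prod_{i=0}^jy_1^i(x_1-c)$. The component of $hgu$ in $F_0$ is $\sum_{\lambda\in Y}h_\lambda\lambda(g)\lambda u$. Let $i$ be the exponent of $y_1$ in $\lambda$. If $i<-j$ then $h_\lambda\in\mathfrak m_D$. If $-j\leq i\leq0$ then $\lambda(g)\in\mathfrak m_D$. If $i\geq1$ then $\lambda u\in\mathbf CQu$. So (8.2.1) gives
$$u\in\mathbb C(D)[y_2^{\pm1}]\,Qu\quad\text{in }\ \mathbb C(D)\otimes_RP'.$$

This fibre is a direct limit of free modules of rank one over the domain $\mathbb C(D)[y_2^{\pm1}]$. The transition maps are right multiplications by translates of $Q$, which are nonzero on $D$. So $u$ generates a free submodule, and $Q|_D$ must be a unit. It is not, because $c\neq-2$. This contradiction shows that some summand $F$ has no simple $H$-submodule. ∎
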